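# Monge–Ampère measures on the set where two potentials agree

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove that two quasi-plurisubharmonic functions on a compact Kähler manifold of dimension $n$ have the same Monge–Ampère measure on the set where they agree, apart from a set of Hausdorff dimension at most $2n-1$. No regularity is assumed, and the bound is sharp. We give applications to equations with singular data, to equilibrium measures and to geodesics.

## 1. Introduction

Throughout, $(X,\omega)$ is a compact Kähler manifold of dimension $n$ and volume $\int_X\omega^n=1$. For $u\in PSH(X,\omega)$ we put $\omega_u=\omega+dd^cu$. If $u$ is unbounded, $\omega_u^n$ is the non-pluripolar product. Pham Hoang Hiep [H] showed that $\omega_u^n=f\,d\mu$ has a Hölder continuous solution if $f\,d\mu$ is a probability measure, $f\in L^p(d\mu)$ for some $p>1$, and
$$\mu(B(z,r))\le Ar^{2n-2+\alpha}\tag{1}$$
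for some $A,\alpha>0$ and all balls. Such a measure may be singular. It is then not clear how much of $\omega_u^n$ is determined by the values of $u$ on a given Borel set.

Bedford and Taylor [BT2] proved that $\omega_u^n=\omega_v^n$ on every plurifine open set on which $u=v$. On the whole set $\{u=v\}$ there is Demailly's inequality $\omega_u^n\ge\omega_v^n$, valid when $u\ge v$ [De]. Equality was proved by Berman [Be1] for envelopes of smooth functions, by Di Nezza and Trapani [DT] when the larger function has bounded Laplacian, and by Di Nezza and Lu [DL] for potentials of finite entropy. In these results the measures on the contact set are absolutely continuous. Equality can fail: the Monge–Ampère measure of a maximum of two smooth potentials charges the real hypersurface along which they cross. Our main result says that there is no failure in any larger dimension.

**Theorem A.** *Let $u,v\in PSH(X,\omega)$. Then there is a Borel set $N$ of Hausdorff dimension at most $2n-1$ such that*
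$$\omega_u^n=\omega_v^n\quad\text{on }\{u=v\}\setminus N.$$

The statement is local, and it also holds for mixed products (Theorem 5.2). For $n=1$, $v=0$ and $u$ a Green function, the local statement is the theorem of Jones and Wolff [JW] on the dimension of harmonic measure. Wolff's examples [W2] show that its analogue for the Laplace operator is false in every real dimension at least three.

The exceptional set disappears under a Hölder condition on the gradient of the larger function.

**Theorem B.** *Let $u,v\in PSH(X,\omega)$ with $v\le u$. If $u\in C^{1,\alpha}(X)$ for some $\alpha>\frac{n-1}{n+1}$, then $\omega_u^n=\omega_v^n$ on $\{u=v\}$.*

We give three applications of Theorem A. The first shows that $\alpha=1$ is a second threshold in the class (1).

**Corollary C.** *Let $\mu$ satisfy (1) with $\alpha>1$, and let $\omega_u^n=f\,d\mu$, $\omega_v^n=g\,d\mu$ with $f,g\in L^1(d\mu)$. Then $f=g$ $\mu$-almost everywhere on each set $\{u=v+c\}$, $c\in\mathbf R$. On every $X$ this fails for $\alpha=1$.*

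**Corollary D.** *Let $K\subset X$ be compact and non-pluripolar, and let $h$ be a continuous quasi-psh function. Put $V=(\sup\{\varphi\in PSH(X,\omega):\varphi\le h\text{ on }K\})^*$. Then*
$$\omega_V^n=1_{K\cap\{V=h\}}\,\omega_h^n$$
*outside a Borel set of dimension at most $2n-1$.*

The unweighted case in $\mathbf C^n$ is the bound for the dimension of the equilibrium measure that Binder and DeMarco [BD] proved for regular polynomial endomorphisms and conjectured in general.

**Corollary E.** *Let $u_0,u_1$ be bounded $\omega$-psh functions, joined by the weak geodesic $(u_t)$. If $\omega_{u_0}^n$ vanishes on Borel sets of dimension at most $2n-1$, then Darvas's distances satisfy*
$$d_p(u_0,u_1)^p=\int_X|\dot u_0|^p\,\omega_{u_0}^n,\qquad p\ge1.$$

This formula is due to Chen and Darvas for smooth endpoints (see [Da]), and to Di Nezza and Lu [DL] for finite entropy.

To prove Theorem A we regularize $u$ at height $\eta$ by Berman's equation [Be2], and call $s_\eta$ the logarithm of the resulting density. The excess $\omega_u^n-\omega_v^n$ on the contact set is the limit of a flux through the level sets of $u-v$. Following this flux from level to level, we show that the mean of $s_\eta$ for the excess measure is at least $(1-o(1))\log(1/\eta)$ along a sequence. A measure of dimension greater than $2n-1$ cannot have so large a mean.

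Several ideas come from earlier work. The subharmonicity of a logarithmic density plays the role of that of $\log|\nabla G|$ in [JW]. It comes from a computation of Schumacher [S], in the twisted form used by Păun [P]. Entropy was brought to the study of contact sets in [DL], and decreasing approximation of the smaller function is used in [DT].

## 2. Preliminaries

We use $dd^c=i\partial\bar\partial$. General references are [BT1-2] and [GZ].

**2.1.** Products of locally bounded psh functions are those of Bedford and Taylor. They extend by multilinearity to differences of such functions. They converge weakly when the potentials converge locally uniformly, or decrease to locally bounded limits. The same holds for products with one factor $dw\wedge d^cw$. They are local in the plurifine topology. For bounded $\omega$-psh functions we have the comparison principle
$$\int_{\{\varphi<\chi\}}\omega_\chi^n\le\int_{\{\varphi<\chi\}}\omega_\varphi^n.$$

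**2.2.** Let $u\ge v$ and $v_2,\dots,v_n$ be locally bounded psh functions, and let $S=dd^cv_2\wedge\dots\wedge dd^cv_n$. Then
$$1_{\{u=v\}}\,dd^c(u-v)\wedge S\ge0.\tag{2}$$
Indeed, plurifine locality gives $dd^c\max(u-\epsilon,v)\wedge S\ge1_{\{u=v\}}dd^cv\wedge S$, and we let $\epsilon\to0$. In particular the measure $1_{\{u=v\}}((dd^cu)^n-(dd^cv)^n)$ is non-negative. We call it the *excess* of the pair $u\ge v$. We use the same term for $\omega$-psh functions.

**2.3.** A Borel set is called *small* if its Hausdorff dimension is at most $2n-1$. Countable unions of small sets are small. If $\lambda$ is a finite measure and $d>0$, then by [M, Theorem 6.9]
$$\mathcal H^d\big(\{x:\limsup_{r\to0}r^{-d}\lambda(B(x,r))=\infty\}\big)=0.\tag{3}$$
The intersection of these sets for $d=2n-1+1/k$, $k\ge2$, is small. So if $\lambda$ is not carried by a small set, there are $A>0$, $0<\alpha<1$ and a compact set $E$ with $\lambda(E)>0$ such that, for all balls,
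$$\lambda(E\cap B(z,r))\le Ar^{2n-1+\alpha}.\tag{4}$$

**2.4.** Most of the proof takes place on a torus $Y=\mathbf C^n/\Gamma$ with the form $\beta=dd^c|z|^2$. The lattice is chosen so that $\int_Y\beta^n=1$. Translations and convolutions with probability kernels preserve $\beta$-psh functions.

Let $\tilde\varphi_r(x)$ be the mean of $\varphi$ on $B(x,r)$, for small $r$. If $\varphi$ is bounded and $\beta$-psh, then $\mu_\varphi=\beta_\varphi\wedge\beta^{n-1}$ is a probability measure, and Jensen's formula gives
$$-Cr^2\le\tilde\varphi_r(x)-\varphi(x)\le C\int_0^r\mu_\varphi(B(x,t))\,t^{1-2n}\,dt.\tag{5}$$

**2.5.** Let $0<\eta\le\frac12$ and $\psi\in C^\infty(Y)$. By the Aubin–Yau theorem [A], [Yau] there is a unique smooth function $\varphi=R_\eta\psi$ with
$$\beta_\varphi>0,\qquad\beta_\varphi^n=e^{(\varphi-\psi)/\eta}\beta^n.$$
By the maximum principle,
$$\psi_1\le\psi_2+c\quad\Longrightarrow\quad R_\eta\psi_1\le R_\eta\psi_2+c.\tag{6}$$
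Hence $R_\eta$ extends to continuous $\psi$ by uniform limits, and (6) persists. The function $R_\eta\psi$ is continuous and $\beta$-psh, and $\int_Ye^{(R_\eta\psi-\psi)/\eta}\beta^n=1$.

**2.6. Lemma.** *Let $\psi$ be continuous. Let $\psi_1$ be smooth, with $|\psi-\psi_1|\le A\eta$ and $0\le\beta_{\psi_1}\le B\beta$. Then*
$$n\log\eta-\operatorname{osc}\psi_1-2A\le\frac{R_\eta\psi-\psi}{\eta}\le n\log B+2A.$$

*Proof.* By (6) we may assume that $\psi=\psi_1$ and $A=0$. Put $\varphi=R_\eta\psi$. At a maximum point of $\varphi-\psi$ we have $\beta_\varphi\le B\beta$, which gives the upper bound. At a minimum point of $\varphi-(1-\eta)\psi$ we have $\beta_\varphi\ge\eta\beta$. So $\varphi-\psi\ge n\eta\log\eta$ at that point, which gives the lower bound. ∎

## 3. Regularization along the level sets

In Sections 3 and 4, $u\ge v$ are continuous $\beta$-psh functions on $Y$. We put
$$w=u-v,\qquad T=\sum_{j=0}^{n-1}\beta_u^j\wedge\beta_v^{n-1-j},\qquad M=dw\wedge d^cw\wedge T,\qquad D=(\beta_u+\beta_v)\wedge T.$$
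The measures $M$ and $D$ are non-negative, $D(Y)=2n$, and $|dd^cw\wedge T|\le D$. The excess of the pair is
$$\nu=1_{\{w=0\}}\,dd^cw\wedge T.$$
Its mass is denoted by $m$. Note that $m\le1$.

Fix $\rho\in C_c^\infty((1,2))$ with $\rho\ge0$ and $\int\rho=1$. For a continuous function $g$ on $Y$ put
$$\langle g\rangle_\tau=\frac1\tau\int_Yg\,\rho(w/\tau)\,dM\quad(\tau>0),\qquad\langle g\rangle_0=\int_Yg\,d\nu.$$

Fix also a smooth convex function $\kappa$ on $\mathbf R$, with $\kappa(x)=x_+$ for $|x|\ge1$ and $\kappa''>0$ on $(-1,1)$. Then $0<\kappa'<1$ on $(-1,1)$. Moreover $0\le\kappa(x)-x_+\le k$, where $k=\kappa(0)\in(0,1)$. Put $\kappa_\eta(x)=\eta\kappa(x/\eta)$ and, for $t\in\mathbf R$,
$$\psi_t=v+\kappa_\eta(w-t),\qquad\varphi_t=R_\eta\psi_t,\qquad s^t=\frac{\varphi_t-\psi_t}{\eta}.$$
Thus $\psi_t$ is a regularized maximum of $u-t$ and $v$. In particular $(z,\zeta)\mapsto\psi_{\operatorname{Re}\zeta}(z)$ is $\beta$-psh on $Y\times\mathbf C$.

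For $t<t'$ the function $\psi_t-\psi_{t'}$ takes values in $[0,t'-t]$. By (6) so does $\varphi_t-\varphi_{t'}$. Hence
$$|s^t-s^{t'}|\le|t-t'|/\eta.\tag{7}$$

The two functions we shall study are
$$s_\eta=\frac{R_\eta u-u}{\eta},\qquad S_\eta(z)=s^{w(z)}(z).$$
Both are continuous. For fixed $\eta$ they depend continuously on $(u,v)$ in the uniform norm.

**3.1. Lemma.** *If $u$ and $v$ are smooth, then $\varphi(z,\zeta)=\varphi_{\operatorname{Re}\zeta}(z)$ is smooth and $\beta$-psh on $Y\times\mathbf C$.*

*Proof.* Smoothness follows from the implicit function theorem. Write $\psi(z,\zeta)=\psi_{\operatorname{Re}\zeta}(z)$. Let $g_{i\bar j}$ be the coefficients of $\beta+dd^c\varphi$ in the directions of $Y$. This matrix is positive definite. For a constant vector field $\xi=\partial_\zeta+\sum a_i\partial_i$ put
$$G=(\beta+dd^c\varphi)(\xi,\bar\xi),\qquad h_j=(\beta+dd^c\varphi)(\xi,\bar\partial_j),\qquad c=G-\sum g^{i\bar j}h_j\overline{h_i}.$$
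At each point $c$ is the minimum of $G$ over all choices of $(a_i)$. So $c$ does not depend on $\xi$, and we must show that $c\ge0$.

Fix $\zeta$ and let $z_0$ be a minimum point of $c(\cdot,\zeta)$. Choose $\xi$ so that $h_j(z_0)=0$ for all $j$. After a linear change of the coordinates $z$, we have $g_{i\bar j}(z_0)=\delta_{ij}$. Since $\partial_ih_j=\xi g_{i\bar j}$, we have at $z_0$
$$0\le\sum_ic_{i\bar i}=\sum_iG_{i\bar i}-\sum_{i,j}|\partial_ih_j|^2-\sum_{i,j}|\bar\partial_ih_j|^2\le\sum_iG_{i\bar i}-\sum_{i,j}|\xi g_{i\bar j}|^2.$$
The last expression is $\xi\bar\xi\log\det(g_{i\bar j})$. By the equation, it equals $\eta^{-1}\big(G-(\beta+dd^c\psi)(\xi,\bar\xi)\big)$. Therefore
$$c(z_0)=G(z_0)\ge(\beta+dd^c\psi)(\xi,\bar\xi)\ge0.\qquad∎$$

**3.2. Proposition.** *The function $S_\eta$ has the following properties.*

(a) $|S_\eta-s_\eta|\le1+w/\eta$.

(b) $dd^cS_\eta\ge-\eta^{-1}(\beta_u+\beta_v)$.

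(c) *If $u,v\in C^{1/2}(Y)$, then $|S_\eta|\le C\log(1/\eta)$, with $C$ independent of $\eta$.*

*Proof.* (a) For $t\ge0$ the function $\psi_t-u$ takes values in $[-t,\eta]$. By (6) so does $\varphi_t-R_\eta u$. Take $t=w(z)$.

(b) By convolution we may assume that $u$ and $v$ are smooth. Put $\Phi(z)=\varphi_{w(z)}(z)$, so that $S_\eta=(\Phi-v)/\eta-k$. For a tangent vector $e$ to $Y$, the chain rule gives
$$(\beta+dd^c\Phi)(e,\bar e)=(\beta+dd^c\varphi)(\hat e,\bar{\hat e})+\partial_t\varphi_t\cdot dd^cw(e,\bar e),$$
where $\hat e=(e,2\partial w(e))$ is tangent to $Y\times\mathbf C$. The first term is non-negative by Lemma 3.1. Since $-1\le\partial_t\varphi_t\le0$ and $dd^cw=\beta_u-\beta_v$, we get $\beta+dd^c\Phi\ge-\beta_u$. Subtracting $\beta_v$ gives (b).

(c) The functions $\psi_t$, $0\le t\le\sup w$, are $\beta$-psh and bounded in $C^{1/2}$, uniformly in $t$ and $\eta$. Convolve them at scale $\eta^2$, and apply Lemma 2.6 with $A=C$ and $B=C\eta^{-4}$. ∎

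The next estimate is the main step. It says that dividing $\eta$ by $\Lambda$ increases the logarithmic density on the level sets by almost $\log\Lambda$.

**3.3. Proposition.** *Let $\Lambda\ge10$, $L=\log\Lambda$ and $\eta'=\Lambda\eta\le\frac12$. Then*
$$\langle S_\eta\rangle_{\eta'}\ge\langle s_{\eta'}\rangle_{\eta'}+(L-3)\langle1\rangle_{\eta'}-C\log L,$$
*where $C$ depends only on $n$ and the fixed functions $\kappa,\rho$.*

*Proof.* Both sides are continuous under uniform convergence of $(u,v)$. So we may assume that $u$ and $v$ are smooth.

Define $H$ by $(\frac12-\frac1\Lambda)kH=L\eta$. Then $\eta\le H\le3L\eta/k$. For $0\le t\le3\eta'$ consider the $\beta$-psh function
$$\chi_t=\tfrac12\psi_t+\big(\tfrac12-\tfrac1\Lambda\big)\big(v+\kappa_H(w-t)\big)+\tfrac1\Lambda R_{\eta'}u.$$
Put $g_t=(\chi_t-\psi_t)/\eta$. Then
$$g_t=s_{\eta'}+\frac{u-\psi_t}{\eta'}+b(w-t),\qquad b(x)=\big(\tfrac12-\tfrac1\Lambda\big)\frac{\kappa_H(x)-\kappa_\eta(x)}{\eta}.$$
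The middle term takes values in $[-1,3]$. We have $b\le L$ everywhere and $b(x)=0$ for $|x|\ge H$. For $|x|\le\eta/2$ we have $\kappa_H(x)\ge kH-\eta/2$ and $\kappa_\eta(x)\le\eta$, so $b(x)\ge L-1$. Thus
$$g_t\le s_{\eta'}+3+L\,1_{\{|w-t|<H\}}\quad\text{on }Y,\tag{8}$$
$$g_t\ge s_{\eta'}+L-2\quad\text{on }\{|w-t|\le\eta/2\}.\tag{9}$$

Let $I_t=\int_Ye^{g_t}\beta^n$. The measure $e^{s_{\eta'}}\beta^n$ has mass $1$. So (8) and Fubini's theorem give
$$\frac1{3\eta'}\int_0^{3\eta'}I_t\,dt\le e^3\Big(1+\Lambda\,\frac{2H}{3\eta'}\Big)\le CL.\tag{10}$$

For $y>0$ let $U=\{g_t>s^t+y\}=\{\varphi_t<\chi_t-y\eta\}$. By the comparison principle,
$$\int_U\beta_{\chi_t}^n\le\int_U\beta_{\varphi_t}^n=\int_Ue^{s^t}\beta^n\le\min(1,e^{-y}I_t).$$
Integration in $y$ gives
$$\int_Y(g_t-s^t)_+\,\beta_{\chi_t}^n\le1+\log(1+I_t).\tag{11}$$

Next, with $\kappa'$ and $\kappa''$ evaluated at $(w-t)/\eta$,
$$2\beta_{\chi_t}\ge\beta_{\psi_t}=\kappa'\beta_u+(1-\kappa')\beta_v+\eta^{-1}\kappa''\,dw\wedge d^cw.$$
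On $\{|w-t|\le\eta/2\}$ the numbers $\kappa'$, $1-\kappa'$ and $\kappa''$ are bounded below by a positive constant. Hence $\beta_{\chi_t}^n\ge c\eta^{-1}M$ on this set, with $c>0$. On the same set, (7) and (9) give
$$g_t-s^t\ge s_{\eta'}+L-3-S_\eta.$$
So (11) implies
$$\frac1\eta\int_{\{|w-t|\le\eta/2\}}(s_{\eta'}+L-3-S_\eta)_+\,dM\le C\big(1+\log(1+I_t)\big).$$

Average this over $t\in[0,3\eta']$. On the left, each point with $\eta'\le w\le2\eta'$ is counted for an interval of values of $t$ of length $\eta$. On the right, use (10) and the concavity of the logarithm. We obtain
$$\frac1{\eta'}\int_{\{\eta'\le w\le2\eta'\}}(s_{\eta'}+L-3-S_\eta)_+\,dM\le C\log L.$$
Since $\rho$ is bounded and supported in $(1,2)$, the proposition follows. ∎

## 4. Estimates on the contact set

For $\tau\ge0$ and $x\ge0$ put
$$\gamma_\tau(x)=\int\min(x,\tau y)\,\rho(y)\,dy.$$
This is a concave function of $\tau$. For $\tau>0$ it is smooth in $x$, and $\gamma_\tau''(x)=-\tau^{-1}\rho(x/\tau)$. Its derivative $\gamma_\tau'$ takes values in $[0,1]$. It equals $1$ on $[0,\tau]$ and $0$ on $[2\tau,\infty)$. For $\tau=0$ we have $\gamma_0=0$, and we set $\gamma_0'=1_{\{0\}}$.

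Let $g$ be a difference of continuous quasi-psh functions. Then, for all $\tau\ge0$,
$$\langle g\rangle_\tau=\int_Yg\,\gamma_\tau'(w)\,dd^cw\wedge T-\int_Y\gamma_\tau(w)\,dd^cg\wedge T.\tag{12}$$
For $\tau=0$ this is the definition. For $\tau>0$ it is Stokes' formula when all functions are smooth, and it follows in general by convolution. Taking $g=1$ we get
$$0\le\langle1\rangle_\tau\le2n,\qquad\lim_{\tau\to0}\langle1\rangle_\tau=m.\tag{13}$$

**4.1. Lemma.** *Let $0\le\tau_0<\tau_1\le\tau_2/2$, and suppose that $|S_\eta|\le K$. Then*
$$\langle S_\eta\rangle_{\tau_0}\ge\langle S_\eta\rangle_{\tau_1}-K\,D(\{\tau_0<w<2\tau_1\})-\frac{4\tau_1}{\eta}D(\{0<w<2\tau_2\})-12nK\frac{\tau_1}{\tau_2}.$$

*Proof.* Let $\theta=(\tau_1-\tau_0)/(\tau_2-\tau_1)$. Then $\theta\le2\tau_1/\tau_2\le1$ and $(1+\theta)\tau_1=\tau_0+\theta\tau_2$. Put
$$\gamma=(1+\theta)\gamma_{\tau_1}-\gamma_{\tau_0}-\theta\gamma_{\tau_2},$$
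and let $\gamma'$ be the same combination of the functions $\gamma'_{\tau_i}$. Concavity in $\tau$ gives $\gamma\ge0$. Also $\gamma\le4\tau_1$, and $\gamma$ vanishes at $0$ and on $[2\tau_2,\infty)$. Finally, $|\gamma'|\le1_{(\tau_0,2\tau_1)}+\theta$.

By Proposition 3.2(b), formula (12) applies to $S_\eta$. It gives
$$\langle S_\eta\rangle_{\tau_0}-\langle S_\eta\rangle_{\tau_1}=\theta\big(\langle S_\eta\rangle_{\tau_1}-\langle S_\eta\rangle_{\tau_2}\big)-\int_YS_\eta\gamma'(w)\,dd^cw\wedge T+\int_Y\gamma(w)\,dd^cS_\eta\wedge T.$$
The first term on the right is at least $-4nK\theta$, by (13). The second is at least $-KD(\{\tau_0<w<2\tau_1\})-2nK\theta$. The third is at least $-\eta^{-1}\int\gamma(w)\,dD$, by Proposition 3.2(b). ∎

**4.2. Theorem.** *If $u,v\in C^{1/2}(Y)$, then*
$$\limsup_{\eta\to0}\frac1{\log(1/\eta)}\int_Ys_\eta\,d\nu\ge m.$$

*Proof.* Fix $\Lambda\ge10$ and put $L=\log\Lambda$. Let
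$$\eta_j=\Lambda^{-j},\qquad a_j=\langle s_{\eta_j}\rangle_{\eta_j},\qquad d_j=D(\{\eta_j<w<2\eta_{j-1}\}).$$
Each point lies in at most two of the sets defining the $d_j$. So $\sum d_j<\infty$, and by dominated convergence
$$\sum_{j\le J}j\,d_j=o(J).\tag{14}$$
By Proposition 3.2(c), $|S_{\eta_j}|\le C_1j$, where $C_1$ depends on $u$, $v$ and $\Lambda$. By Proposition 3.2(a) and (13),
$$|a_j-\langle S_{\eta_j}\rangle_{\eta_j}|\le6n.\tag{15}$$

For $j\ge4$ apply Lemma 4.1 with $\eta=\tau_0=\eta_j$, $\tau_1=\eta_{j-1}$ and $\tau_2=\sqrt{\eta_j}$. Since $D(\{0<w<\tau\})\to0$ as $\tau\to0$, we get
$$\langle S_{\eta_j}\rangle_{\eta_j}\ge\langle S_{\eta_j}\rangle_{\eta_{j-1}}-C_1j\,d_j-o(1).$$
Combine this with (13), (15) and Proposition 3.3. This gives
$$a_j\ge a_{j-1}+mL-C\log L-C_1j\,d_j-o(1),$$
where $C$ does not depend on $\Lambda$. Summing and using (14), we obtain
$$a_J\ge J(mL-C\log L)-o(J).$$

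Now apply Lemma 4.1 with $\tau_0=0$, $\eta=\tau_1=\eta_J$ and $\tau_2=\sqrt{\eta_J}$. With (15) it gives
$$\int_YS_{\eta_J}\,d\nu\ge a_J-6n-C_1J\,D(\{0<w<2\eta_J\})-o(1)=a_J-o(J).$$
On $\{w=0\}$ we have $|S_{\eta_J}-s_{\eta_J}|\le1$. Since $\log(1/\eta_J)=JL$, the upper limit in the statement is at least $m-C(\log L)/L$. Let $\Lambda\to\infty$. ∎

We now bound the same integral from above.

**4.3. Proposition.** *Let $0<\alpha<1$. The following hold for small $\eta$, with $C$ independent of $\eta$.*

(a) *If $\nu(B(z,r))\le Ar^{2n-1+\alpha}$ for all balls, then*
$$\int_Ys_\eta\,d\nu\le m\,\frac{1-\alpha}{1+\alpha}\log\frac1\eta+C.$$

(b) *If $u\in C^{1,\alpha}(Y)$, then*
$$s_\eta\le n\,\frac{1-\alpha}{1+\alpha}\log\frac1\eta+C.$$

*Proof.* Put $r=\eta^{1/(1+\alpha)}$ and $s=s_\eta$.

(a) We may assume that $m>0$. The first inequality in (5), applied to $R_\eta u$, gives
$$s\le\tilde s_r+\eta^{-1}(Cr^2+\tilde u_r-u).$$
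The second inequality in (5) and Fubini's theorem give
$$\int_Y(\tilde u_r-u)\,d\nu\le C\int_0^r\Big(\int_Y\nu(B(y,t))\,d\mu_u(y)\Big)t^{1-2n}\,dt\le Cr^{1+\alpha}=C\eta.$$
Thus $\int s\,d\nu\le\int\tilde s_r\,d\nu+C$. By Jensen's inequality and $\int_Ye^s\beta^n=1$,
$$\exp\Big(\frac1m\int_Y\tilde s_r\,d\nu\Big)\le\frac{C}{r^{2n}}\int_Ye^{s(y)}\,\nu(B(y,r))\,\beta^n(y)\le Cr^{\alpha-1}.$$
Taking logarithms proves (a).

(b) Let $\psi_1$ be the convolution of $u$ with a radial kernel at scale $r$. Then $|\psi_1-u|\le Cr^{1+\alpha}=C\eta$ and $0\le\beta_{\psi_1}\le Cr^{\alpha-1}\beta$. Apply Lemma 2.6. ∎

## 5. Main results

**5.1. Proposition.** *Let $u\ge v$ be bounded $\frac12\beta$-psh functions on $Y$, and let $\lambda=1_{\{u=v\}}(\beta_u^n-\beta_v^n)$. Then $\lambda$ is carried by a small set. If $u\in C^{1,\alpha}(Y)$ with $\frac{n-1}{n+1}<\alpha<1$, then $\lambda=0$.*

*Proof.* **Step 1.** Assume that $u,v\in C^{1/2}(Y)$. The second assertion follows from Theorem 4.2 and Proposition 4.3(b), because $n(1-\alpha)<1+\alpha$.

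Suppose that the first assertion fails. By 2.3 there is a compact set $E\subset\{u=v\}$ with $\lambda(E)>0$ that satisfies (4). Choose a smooth function $h_0\ge0$ whose zero set is $E$. Put $h=\epsilon h_0^2$, with $\epsilon>0$ so small that $dd^ch\ge-\frac12\beta$.

Then $u+h\ge v$ are $\beta$-psh functions of class $C^{1/2}$, and they agree exactly on $E$. The continuous form $dd^ch$ vanishes on $E$. So the excess of this new pair is $1_E\lambda$. Theorem 4.2 and Proposition 4.3(a) give
$$\lambda(E)\le\frac{1-\alpha}{1+\alpha}\,\lambda(E),$$
where $\alpha$ is the exponent in (4). This is a contradiction.

**Step 2.** In the general case put
$$u^j(z)=\sup_{a\in\mathbf C^n}\big(u(z+a)-j|a|^{1/2}\big),$$
and define $v^j$ in the same way. These functions are $\frac12\beta$-psh and of class $C^{1/2}$. They decrease to $u$ and $v$ as $j\to\infty$.

Let $N_0$ be the set in (3) for the measure $\mu_u$ and $d=2n-1$. It is small. If $x\notin N_0$, then (5) gives $\tilde u_r(x)\le u(x)+C_xr$. As in [H, Section 4], take $r=|a|^{1/2}$ for small $a$. Then
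$$u(x+a)\le\tilde u_r(x+a)+Cr^2\le\tilde u_r(x)+C\|u\|_\infty\frac{|a|}r+Cr^2\le u(x)+C_x'|a|^{1/2}.$$
Since $u$ is bounded, $u^j(x)=u(x)$ for all large $j$. Hence the sets $Z_j=\{u^j=u=v\}$ cover $\{u=v\}\setminus N_0$.

For $l\ge j$ we have $v\le v^l\le u^j$, with equality on $Z_j$. By Step 1, $\beta_{v^l}^n=\beta_{u^j}^n$ on $Z_j$ outside a small set $N_{j,l}$. By (2), $\beta_{u^j}^n\ge\beta_u^n$ on $Z_j$. Let $N$ be the union of $N_0$ and all the $N_{j,l}$. It is small, and
$$\beta_{v^l}^n\ge1_{Z_j\setminus N}\,\beta_u^n\qquad(l\ge j).$$
The right side does not depend on $l$. Letting $l\to\infty$, we get the same inequality for $\beta_v^n$. Thus $\lambda(Z_j\setminus N)=0$ for every $j$, and $\lambda$ is carried by $N$.

If $u\in C^{1,\alpha}(Y)$, then $u^j=u$ for large $j$. For such $j$, the second assertion of Step 1 allows us to take the sets $N_{j,l}$ empty. The same limit then gives $\lambda=0$. ∎

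**5.2. Theorem.** *Let $u_1,\dots,u_n,v_1,\dots,v_n$ be differences of locally bounded psh functions on an open set $\Omega\subset\mathbf C^n$. Then there is a small set $N$ such that*
$$dd^cu_1\wedge\dots\wedge dd^cu_n=dd^cv_1\wedge\dots\wedge dd^cv_n\quad\text{on }\bigcap_i\{u_i=v_i\}\setminus N.$$

*Proof.* Write $u_i=a_i-c_i$ and $v_i=b_i-c_i$, with $a_i,b_i,c_i$ psh and locally bounded. By multilinearity and polarization, it suffices to compare $(dd^cu)^n$ and $(dd^cv)^n$ for two locally bounded psh functions. Comparing each of them with $\max(u,v)$, we may assume that $u\ge v$. The problem is local, since countable unions of small sets are small.

Work near $0\in\Omega$. Choose $r$ so that $\overline{B(0,3r)}$ lies in $\Omega$ and embeds in $Y$. Let $|u|,|v|\le c_0$ on this ball. Put $A=(c_0+1)/r^2$ and $q=A(|z|^2-2r^2)$. Define
$$U=\frac{\kappa(u-q)}{2A},\qquad V=\frac{\kappa(v-q)}{2A}.$$
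These functions vanish for $2r\le|z|<3r$, and we extend them by zero to $Y$. They are $\frac12\beta$-psh, because $q+\kappa(u-q)$ and $q+\kappa(v-q)$ are psh. Also $U\ge V$. On $B(0,r)$,
$$U-V=\frac{u-v}{2A},\qquad\beta_U=\frac\beta2+\frac{dd^cu}{2A},\qquad\beta_V=\frac\beta2+\frac{dd^cv}{2A}.$$
Write $\beta_U^n-\beta_V^n=dd^c(U-V)\wedge\sum_j\beta_U^j\wedge\beta_V^{n-1-j}$ and expand the sum. By (2), each term is non-negative on $\{u=v\}\cap B(0,r)$. Hence on this set
$$0\le(dd^cu)^n-(dd^cv)^n\le(2A)^n(\beta_U^n-\beta_V^n).\tag{16}$$
Proposition 5.1 completes the proof. ∎

*Proof of Theorem A.* In a coordinate ball write $\omega=dd^cq$. On $\{u+q>-j\}$ the non-pluripolar product $\omega_u^n$ equals $(dd^c\max(u+q,-j))^n$. It does not charge $\{u=-\infty\}$. The same holds for $v$. Apply Theorem 5.2 to the truncated functions for each $j$, and take the union of the exceptional sets. ∎

*Proof of Theorem B.* We may assume that $\alpha<1$. After the same truncation we have locally bounded psh functions $u\ge v$, with $u$ of class $C^{1,\alpha}$. The function $U$ in the proof of Theorem 5.2 then belongs to $C^{1,\alpha}(Y)$. Apply (16) and the second assertion of Proposition 5.1. ∎

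*Proof of Corollary C.* If $\alpha>1$, then $\mu$ vanishes on small sets. So the first assertion is Theorem A for $u$ and $v+c$.

For the second, take a smooth function $\chi$ with $\omega_\chi>0$ that takes the value $0$ and has it as a regular value. Let $S=\{\chi=0\}$, $u=\max(\chi,0)$ and $v=0$. Off $S$ the measure $\omega_u^n$ has bounded density. On $S$ it is a positive smooth multiple of the surface measure $dV_S$. The measure $\mu=\omega^n+dV_S$ satisfies (1) with $\alpha=1$. On $S$ we have $u=v$ and $f>0=g$. ∎

This example also shows that the number $2n-1$ in Theorem A cannot be lowered.

*Proof of Corollary D.* The function $V$ is bounded and $\omega$-psh. By the usual balayage argument [BT1], [GZ], the measure $\omega_V^n$ vanishes on the open sets $X\setminus K$ and $\{V<h\}$. The set $K\cap\{V>h\}$ is pluripolar. So $\omega_V^n$ is carried by $K\cap\{V=h\}$. Apply Theorem 5.2 to local potentials of $\omega_V$ and $\omega_h$.

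In $\mathbf C^n$, the equilibrium measure $(dd^cV_K^*)^n$ is carried by $\{V_K^*=0\}$. Theorem 5.2 applies to the pair $V_K^*$, $0$. ∎

*Proof of Corollary E.* For $\tau\in\mathbf R$ let $P_\tau$ be the largest $\omega$-psh function below $\min(u_0,u_1-\tau)$. We use the following facts, for which see [Da].

- The measure $\omega_{P_\tau}^n$ is carried by $\{P_\tau=\min(u_0,u_1-\tau)\}$.
- We have $\{\dot u_0\ge\tau\}=\{P_\tau=u_0\}$ and $|\dot u_0|\le\sup|u_0-u_1|$.
- If smooth Kähler potentials $u_0^j,u_1^j$ decrease to $u_0,u_1$, then the stated formula holds for them, and $d_p(u_0^j,u_1^j)\to d_p(u_0,u_1)$.

Choose such sequences. The corresponding envelopes $P_\tau^j$ decrease to $P_\tau$. Put $F(\tau)=\omega_{u_0}^n(\{P_\tau=u_0\})$, and define $F_j$ in the same way. These are the distribution functions of the initial velocities, which are uniformly bounded. So it suffices to show that $F_j(\tau)\to F(\tau)$ for all but countably many $\tau$.

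Suppose that uniformly bounded $\omega$-psh functions $\varphi_j$ and $a_j\ge b_j$ decrease to $\varphi$, $a$ and $b$. Then
$$\limsup_j\omega_{\varphi_j}^n(\{a_j=b_j\})\le\omega_\varphi^n(\{a=b\}).\tag{17}$$
Indeed $\int e^{l(b_j-a_j)}\omega_{\varphi_j}^n\to\int e^{l(b-a)}\omega_\varphi^n$ for each $l>0$ [GZ, Theorem 4.26], and we let $l\to\infty$.

By (17), $\limsup F_j\le F$. By (2) and the first fact above,
$$F_j(\tau)\ge1-\omega_{P_\tau^j}^n(\{P_\tau^j=u_1^j-\tau\}).$$
So (17) also gives
$$\liminf_jF_j(\tau)\ge\omega_{P_\tau}^n(\{P_\tau=u_0<u_1-\tau\}).$$
On $\{P_\tau=u_0\}$ we have $\omega_{P_\tau}^n\le\omega_{u_0}^n$. Hence neither measure charges a small subset of this set, and by Theorem A they are equal on it. Therefore
$$\liminf_jF_j(\tau)\ge F(\tau)-\omega_{u_0}^n(\{u_1-u_0=\tau\}).$$
The last term vanishes for all but countably many $\tau$. ∎

**5.3. Remark.** The proof does not show that $N$ can be taken of $\sigma$-finite $\mathcal H^{2n-1}$-measure, as in Wolff's refinement [W1] of the Jones–Wolff theorem. Nor does it decide whether the exponent in Theorem B is optimal for $n\ge2$.
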